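# Finite-strain Eulerian visco-elastodynamics without hyperviscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global existence of finite-energy weak solutions for three-dimensional compressible finite-strain visco-elastodynamics, with Kelvin–Voigt rheology in the volumetric part and Jeffreys rheology in the deviatoric part. Earlier existence theorems for this model add a nonlinear hyperviscosity and a gradient of the inelastic distortion rate. We remove both terms. The stored energy must satisfy growth conditions but no convexity condition, and the initial data need no derivatives.

## 1. The problem and earlier results

Let $\Omega\subset\mathbb R^3$ be a bounded Lipschitz domain, $I=(0,t_*)$ any bounded interval, and $Q=I\times\Omega$. The unknowns are the density $\rho$, the velocity $v$, and the elastic distortion $F\in\mathcal G:=GL^+(3)$. They satisfy

$$
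\begin{aligned}
&\partial_t\rho+\operatorname{div}(\rho v)=0,\\
&\partial_t(\rho v)+\operatorname{div}(\rho v\otimes v)=\operatorname{div}\big(T(F)+\mathbb De(v)\big)+\rho g,\\
&\partial_tF+v\cdot\nabla F=(\nabla v)F-F\,\Pi(F),
\end{aligned}\tag{1}
$$

with $v\cdot n=0$ and zero tangential traction on $\partial\Omega$. Here $e(v)$ is the symmetric gradient, $\varphi$ is the stored energy per actual volume, and $T=\varphi'F^\top+\varphi\mathbb I$. The Jeffreys flow rule, with a modulus $G>0$, is

$$G\,\Pi=M:=\operatorname{dev}(F^\top\varphi'(F)).\tag{2}$$

The sign in (2) is the one required by the energy balance in [1].

**Known results.** Roubíček [1, Proposition 3.2] proves existence after two modifications:

- the term $-\operatorname{div}(\mu_1|\nabla^2v|^{s_1-2}\nabla^2v)$ is added to the stress;
- the term $\operatorname{div}(\mu_2|\nabla\Pi|^{s_2-2}\nabla\Pi)$ is added to the flow rule.

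He assumes $\mu_1,\mu_2>0$ and $s_1,s_2>3$, a polyconvex energy, and $\rho_0,F_0\in W^{1,r}$ with $r>3$. Related Eulerian results [2, 3] allow nonconvex energies. They retain the hyperviscosity and, when there is inelastic flow, the gradient of its rate.

Without hyperviscosity, weak solutions of related compressible models are known with stress diffusion [4], or when the extra stress is reduced to a scalar [5]. For a constant-density, small-strain analogue of (1), Eiter [6] obtains weak solutions with stress diffusion and energy-variational solutions without it. Unregularized weak solutions are known for *incompressible* models with specific energies, notably the Giesekus model [7, 8, 9]. I know of no large-data weak existence theorem for (1) itself.

**What is new.** Theorem 1 treats $\mu_1=\mu_2=0$, with no stress diffusion and no defect measures. It allows nonconvex and anisotropic energies, nonmonotone pressures, any positive definite viscosity tensor, and measurable finite-energy data. The main tool is a compactness theorem for $F$, Theorem 3.

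**Ideas from elsewhere.** The proof uses renormalization [10] and the effective viscous flux and oscillation estimates of Lions and Feireisl [11, 12]. It also uses Masmoudi's idea of propagating compactness through a transported defect [7]. Localizing along the flow is related to the weights of Bresch and Jabin [13]. Using the sign of the energy defect to handle anisotropy follows Bresch and Burtea [14]. For kinetic equations satisfied by Young measures in such systems, see [15].

## 2. The main theorem

Write $J=\det F$ and $\sigma=1/J$. For $b\in C^1(\mathcal G)$ put $T_b=b'F^\top+b\mathbb I$. Define

$$T=T_\varphi=S-p\mathbb I,\qquad \operatorname{tr}S=0,\qquad \xi=F^\top\varphi':\Pi .$$

Fix $\gamma\ge9/5$ and $\beta>0$, and let $h(J)=J^{-\gamma}+J^\beta$. The letters $c,C$ denote positive constants. We assume:

**(A1)** $\varphi\in C^2(\mathcal G)$ has compact sublevel sets, and $c(h+|S|)\le\varphi\le C(h+|S|)$.

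**(A2)** $|p|\le C\varphi$ and $p\operatorname{sgn}(1-J)\ge ch-C(1+|S|)$.

**(A3)** $\Pi$ is locally Lipschitz and trace-free, $\xi\ge0$, and $|S|^2+|\Pi|^2\le C(1+\xi)$.

**(A4)** $\mathbb D$ is a constant symmetric positive definite map on symmetric matrices, and $g\in L^1(I;L^\infty(\Omega))$.

Let $\mathcal V$ be the space of smooth fields on $\overline\Omega$ tangent to $\partial\Omega$, and let $V$ be its closure in $H^1$. Balance laws include their initial values and are tested with functions in $C_c^\infty([0,t_*)\times\overline\Omega)$. Test functions for momentum are tangent to $\partial\Omega$.

The equation for $F$ is understood in the renormalized sense: for every $b\in C_c^1(\mathcal G)$,

$$\partial_tb(F)+\operatorname{div}(b(F)v)=T_b(F):\nabla v-b'(F):F\Pi(F),\qquad b(F)|_{t=0}=b(F_0).\tag{3}$$

**Theorem 1.** *Assume (A1)–(A4). Let $\rho_0$, $v_0$ and $F_0:\Omega\to\mathcal G$ be measurable, with*

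$$0<r_-\le\rho_0\det F_0\le r_+<\infty,\qquad E_0:=\int_\Omega\tfrac12\rho_0|v_0|^2+\varphi(F_0)<\infty .$$

*Then there are $\rho$, $v\in L^2(I;V)$ and $F:Q\to\mathcal G$ satisfying (3) and the first two equations of (1) with these data. For a.e. $t$,*

$$\int_\Omega\Big(\tfrac12\rho|v|^2+\varphi(F)\Big)(t)+\int_0^t\!\!\int_\Omega\big(\mathbb De(v):e(v)+\xi(F)\big)\le E_0+\int_0^t\!\!\int_\Omega\rho g\cdot v.\tag{4}$$

*Moreover, $r_-\le\rho\det F\le r_+$ a.e., so $\rho>0$ a.e. Also $\rho,S(F),\Pi(F)\in L^2(Q)$ and $T(F)\in L^{1+1/(5\gamma)}(Q)$.*

**Admissible flow rules.** If $\varphi$ is frame-indifferent, then $S$ is symmetric and $M=F^\top SF^{-\top}$. Hence $|S|^2=\operatorname{tr}M^2\le|M|^2$, and (2) satisfies (A3). So does the viscoplastic rule $G\Pi=(|M|-y_0)_+M/|M|$ with yield stress $y_0$.

**Admissible energies.** Let $\bar F=J^{-1/3}F$ and

$$U=\tfrac K2(J-1)^2+\epsilon J^{-\varkappa},\qquad W=\sum_{l=1}^La_l\operatorname{tr}\big((\bar F\bar F^\top)^{s_l/2}\big),$$

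where $K,\epsilon,a_l>0$ and $s_l\ne0$. This includes neo-Hookean, Mooney–Rivlin and Ogden materials.

The extreme singular values of $\bar F$ satisfy $\lambda_-\le1\le\lambda_+$. The extreme eigenvalues of $W'F^\top$ differ by $\sum a_l|s_l||\lambda_+^{s_l}-\lambda_-^{s_l}|$. Therefore $cW\le1+|W'F^\top|\le CW$. It follows that (A1) and (A2) hold for both of these energies:

- $\varphi=U+W$ with $\varkappa\ge9/5$, where $p=-(JU)'-W$, $\gamma=\varkappa$ and $\beta=2$;
- $\varphi=(U+W)/J$ with $\varkappa\ge4/5$, where $p=-U'$, $\gamma=\varkappa+1$ and $\beta=1$.

The assumptions survive any positive $C^2$ modification of $\varphi$ on a compact set. Anisotropic multiwell energies are thus included.

**Scope.** The growth conditions are not needed for the regularized system in [1]. They exclude a merely logarithmic barrier at $J=0$, and (A3) excludes $\Pi\equiv0$. We obtain an energy inequality, where [1] obtains an equality. We make no claim about uniqueness or about convergence of a time discretization.

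## 3. Tools

We use the fundamental theorem on Young measures, the Mikhlin and Aubin–Lions theorems, and Schaefer's fixed-point theorem. We also use the following facts; for (K) and (B) see [16, Chapter 10].

**(W)** Suppose $y_n$ is bounded in $L^\infty(I;L^s)$ with $s>6/5$, and $y_n(t)\rightharpoonup y(t)$ for a.e. $t$. If $w_n\rightharpoonup w$ in $L^2(I;H^1)$, then $\int_Qy_nw_n\to\int_Qyw$. This follows from the compactness of $L^s\subset(H^1)^*$.

**(K)** Uniformly over measurable $A\subset\Omega$ with $|A|\ge|\Omega|/2$,
$$\|w\|_{H^1}\le C\big(\|e(w)\|_{L^2}+\|w\|_{L^2(A)}\big).$$

**(B)** The Bogovskii operator $\mathcal B$ is a right inverse of the divergence on mean-zero functions. For $1<r<\infty$, on mean-zero elements, it is bounded from $L^r$ to $W_0^{1,r}$ and from $(W^{1,r'})^*$ to $L^r$.

Fix $v\in L^2(I;V)$. For $f\in L^\infty(Q)$ and $z\in L^1(Q)$, write $Df=z$ if $\partial_tf+\operatorname{div}(fv)=z+f\operatorname{div}v$.

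**Lemma 2.** *Let $f=(f_1,\dots,f_N)$ be bounded, with $Df\in L^1(Q)$ and initial value $f_0$. For $H\in C^1$ we have $DH(f)=H'(f)\cdot Df$, with initial value $H(f_0)$.*

*Proof.* For test functions vanishing near $\partial\Omega$, mollify in space and apply the DiPerna–Lions commutator lemma [10].

In a boundary chart write $\Omega=\{d>0\}$, where $d=x_3-a(x_1,x_2)$ and $a$ is Lipschitz. Multiply the test function by $\min\{1,(d/\varepsilon-1)_+\}$. The function $v\cdot\nabla d$ vanishes at $d=0$, and $\nabla d$ is independent of $x_3$. The resulting error is therefore at most
$$\frac C\varepsilon\int_{\{d<2\varepsilon\}}|v\cdot\nabla d|\le C\int_{\{d<2\varepsilon\}}|\partial_3v|\to0.\qquad\square$$

Choose a smooth nonincreasing function $\zeta_*$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\zeta_i(F)=\zeta_*\big(i^{-1}\log(|F|^2+|F^{-1}|^2)\big)$. Then

$$\zeta_i\in C_c^\infty(\mathcal G),\qquad\zeta_i\uparrow1,\qquad|\zeta_i'F^\top|+|F^\top\zeta_i'|\le C/i.\tag{5}$$

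Applying (3) to $b\zeta_i$ and using dominated convergence gives the following extension.

**(E)** If $\Pi(F)\in L^2(Q)$, then (3) holds for every $b\in C^1(\mathcal G)$ such that $b(F_0)\in L^1$ and $b(F)$, $b'(F)F^\top$, $F^\top b'(F)\in L^2(Q)$.

For the neo-Hookean and Mooney–Rivlin examples, (E) gives the ordinary distributional equation for $J^{-1/3}F$ when $\varphi=U+W$, and for $J^{-5/6}F$ when $\varphi=(U+W)/J$.

## 4. Compactness of the distortion

Our intermediate approximations may contain vacuum. We therefore work in the one-point compactification $\mathcal G^*=\mathcal G\cup\{\infty\}$.

In this section (A1)–(A3) are replaced by weaker assumptions: $\varphi\in C^2(\mathcal G)$, $\Pi$ is locally Lipschitz, and

$$\inf\varphi>0,\qquad c\varphi\le1+|T|\le C\varphi,\qquad\xi\ge0,\qquad\operatorname{tr}\Pi\le0.\tag{6}$$

Fix $k>0$. At $\infty$ set $\varphi=k$, $T=k\mathbb I$, $\sigma=0$ and $\Pi=0$. Terms containing an $F$-derivative are set to zero there. Define
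$$\mathcal C=C_c^1(\mathcal G)+\mathbb R,\qquad T^i=\zeta_iT+(1-\zeta_i)k\mathbb I.$$

Let $\eta_n$ be either the Dirac mass for every $n$, or even, nonnegative spatial mollifiers whose radii tend to zero.

**Theorem 3.** *Assume (6) and the following.*

**(H1)** *$v_n\rightharpoonup v$ and $u_n\rightharpoonup v$ in $L^2(I;V)$. On each compact subset of $\Omega$, for large $n$, we have $u_n=\eta_n*v_n$ and*
$$\partial_tm_n+\operatorname{div}(m_n\otimes u_n)=\operatorname{div}\Sigma_n+f_n,\qquad\Sigma_n=\mathbb De(v_n)+\eta_n*T_n.$$
*Here $f_n$ is bounded in $L^1(Q)$, and $m_n$ converges in $C_w(\bar I;L^{9/7})$.*

**(H2)** *$F_n:Q\to\mathcal G^*$ satisfies (3) with $u_n,\Pi_n,F_{0n}$ in place of $v,\Pi,F_0$. Here $\Pi_n\to\Pi$ locally uniformly, and $F_{0n}\to F_0\in\mathcal G$ a.e.*

**(H3)** *For some $q\in(1,2)$,*
$$\lim_i\limsup_n\|T_n-T^i(F_n)\|_{L^q(Q)}=0.$$
*In addition, either $T_n$ is bounded in $L^2(Q)$, or $\eta_n$ is the Dirac mass and $\operatorname{dev}T_n$ is bounded in $L^2(Q)$.*

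**(H4)** *$\sup_i\limsup_n\int_Q\big(\zeta_i(\sigma^2+|\Pi|^2)\big)(F_n)<\infty$.*

*Then a subsequence of $F_n$ converges a.e. in $\mathcal G^*$.*

We derive a transport equation for the Young measure of $F_n$. We then show that the fluctuations of the stress do nonpositive work, and use this to prove that the measure remains a Dirac mass.

### Step 1. The equation for the Young measure

Pass to a subsequence generating a Young measure $\nu_{t,x}$ on $\mathcal G^*$. Write
$$\langle b\rangle=\int b\,d\nu_{t,x},\qquad\operatorname{Var}b=\langle|b-\langle b\rangle|^2\rangle.$$
Let $\mathcal H=L^2(dt\,dx\,d\nu)$, with inner product $(\cdot,\cdot)$ and norm $\|\cdot\|$. Let $\mathcal H_0$ be the subspace where $\langle a\rangle=0$ a.e.

Finite sums of functions $\theta b$, with $\theta\in C_c^\infty(Q)$ and $b\in\mathcal C$, are dense in $L^r(dt\,dx\,d\nu)$ for $r<\infty$. Hence the space $\mathcal A$ of finite sums of functions $\theta(b-\langle b\rangle)$ is dense in $\mathcal H_0$. We use the same notation for matrix-valued functions.

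For $a\in\mathcal A$ put $a_n=a(t,x,F_n)$, extended by zero outside $\Omega$. Then $\|a_n\|_{L^2(Q)}\to\|a\|$. By (H2), $b(F_n)\to\langle b\rangle$ in $C_w(\bar I;L^2)$, so $a_n(t)\rightharpoonup0$ for every $t$.

By separability, we may assume that $b(F_n)\nabla u_n$ converges weakly in $L^2$ for every $b\in C(\mathcal G^*)$. The functional $a\mapsto\lim\int_Q\nabla u_n:a_n$ is bounded on $\mathcal H_0$. It is therefore represented by a matrix field $\ell\in\mathcal H_0$, and
$$b(F_n)\nabla u_n\rightharpoonup\langle b\,(\nabla v+\ell)\rangle.$$

Write $Xb=b':((\nabla v)F-F\Pi)$. Passing to the limit in (H2) with (W) gives

$$D\langle b\rangle=\langle Xb\rangle+\langle T_b:\ell\rangle,\qquad\langle b\rangle|_{t=0}=b(F_0),\qquad b\in\mathcal C.\tag{7}$$

By (H4), $\langle\sigma^2+|\Pi|^2\rangle\in L^1(Q)$. By (H3), $T^i$ is Cauchy in $L^q(dt\,dx\,d\nu)$, and its pointwise limit is $T$. Consequently

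$$\int_QT_n:a_n\to\int_Q\langle T:a\rangle,\qquad a\in\mathcal A.\tag{8}$$

### Step 2. An effective flux identity

Let $P$ be a real Fourier multiplier operator whose symbol is odd, smooth away from zero, and homogeneous of degree $-1$. Put $P_n=\eta_n*P$. We claim that

$$\int_Q\vartheta\,\Sigma_n:\nabla P_na_n\to0\qquad\text{for }a\in\mathcal A,\ \vartheta\in C_c^\infty(\Omega).\tag{9}$$

By linearity we may work componentwise and take $a=\theta(b-\langle b\rangle)$. The operators $K_n^l=\partial_lP_n$ are self-adjoint and uniformly bounded on $L^r$ for $1<r<\infty$. For smooth compactly supported $\psi$,

$$[\psi,K_n^l]a_n(t)\to0\quad\text{in }L^r_{\rm loc},\qquad r<\infty.\tag{10}$$

Indeed, $[\psi,\partial_lP]$ has a kernel of size $O(|x-y|^{-2})$, so it is locally compact. The operator norm of $[\psi,\eta_n*]$ tends to zero.

By (H2) and (7),
$$\partial_ta_n+\operatorname{div}(a_nu_n)+\operatorname{div}\big(\theta\langle b\rangle(u_n-v)\big)=z_n,\qquad z_n\rightharpoonup0\ \text{ in }L^2(Q).$$
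Thus $\vartheta P_na_n$ lies in $L^\infty(I;W^{1,r})$ for every $r<\infty$, and its time derivative lies in $L^2(I;L^6)$. Since $m_n\otimes u_n\in L^2(I;L^{18/17})$, it is an admissible test function in (H1).

By compact embedding, $P_na_n\to0$ uniformly on $Q$. The terms containing $f_n$ or $\nabla\vartheta$ therefore tend to zero. If $y_n$ is the relevant component of $\vartheta m_n$, the remaining inertial terms are

$$\int_Qy_nP_nz_n-\sum_l\int_Q(u_n-v)_l\,\theta\langle b\rangle K_n^ly_n+\sum_l\int_Qu_{n,l}\big(y_nK_n^la_n-a_nK_n^ly_n\big).$$

The first two tend to zero by (W), because $P_nz_n$ and $u_n-v$ tend weakly to zero in $L^2(I;H^1)$.

The last bracket is bounded in $L^\infty(I;L^{5/4})$. At each time, its integral against $\psi$ equals $\int y_n[\psi,K_n^l]a_n$, which tends to zero by (10). Another application of (W) proves (9).

### Step 3. The stress has integrable variance

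We claim that

$$\widetilde T:=T-\langle T\rangle\in\mathcal H_0.\tag{11}$$

By (8) and the density statement in Step 1 with $r=q'$, it suffices to prove $|\lim\int_QT_n:a_n|\le C\|a\|$ for $a\in\mathcal A$.

In the first case of (H3) this is immediate. In the second case, only the trace needs an argument. Applying (9) to a scalar $a$ with $P=\nabla\Delta^{-1}$, and with $\vartheta=1$ on the support of $a$, gives
$$\tfrac13\lim\int_Qa_n\operatorname{tr}T_n=-\lim\int_Q\vartheta\big(\mathbb De(v_n)+\operatorname{dev}T_n\big):\nabla^2\Delta^{-1}a_n.$$
The right side is bounded by $C\|a\|$. This proves (11), even though $T$ itself need not belong to $\mathcal H$.

### Step 4. Stress fluctuations dissipate

We prove that

$$\langle T:\ell\rangle\le-c\langle|\ell|^2\rangle\qquad\text{a.e. in }Q.\tag{12}$$

The operator $\mathcal L=-\operatorname{div}\mathbb De(\cdot)$ has a symmetric symbol $A(y)\ge c|y|^2\mathbb I$. The operator $\mathcal R=\nabla\mathcal L^{-1}\operatorname{div}$ has symbol $B\mapsto-(A(y)^{-1}By)\otimes y$. This symbol is symmetric. With $z=A(y)^{-1}By$, it satisfies
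$$-\mathcal R(y)B:B=A(y)z\cdot z\ge c|\mathcal R(y)B|^2.$$
Since $0\le\hat\eta_n^2\le1$, the operators $\mathcal R_n=\eta_n*\eta_n*\mathcal R$ are self-adjoint, uniformly bounded, and satisfy

$$\int w:\mathcal R_nw\le-c\|\mathcal R_nw\|_{L^2}^2.\tag{13}$$

Fix $\theta\in C_c^\infty(Q)$, and choose $\vartheta=1$ near its spatial support. Apply (9) to $\theta a$ with $P=\mathcal L^{-1}\operatorname{div}$. By (W), we may replace $\vartheta e(v_n)$ by $e(\vartheta v_n)$. The viscous term then equals $-\int_Q\nabla u_n:\theta a_n$.

In the elastic term, commute $\theta$ with the multipliers using (10) and the $L^q$ bound on $T_n$. We obtain

$$(\theta\ell,a)=\lim_n\int_Q\theta T_n:\mathcal R_na_n.\tag{14}$$

We next replace $\theta T_n$ by an element of $\mathcal A$. Let $\tau_N$ be a smooth, bounded, $1$-Lipschitz truncation, applied entrywise and equal to the identity on $[-N,N]$.

We have $\operatorname{Var}(T-\tau_NT)\le4\operatorname{Var}T$. By (11) and dominated convergence, $\tau_NT-\langle\tau_NT\rangle\to\widetilde T$ in $\mathcal H$. Choose $i(N)\to\infty$ sufficiently fast and put $b^N=\tau_N(T^{i(N)})$. The entries of $b^N$ belong to $\mathcal C$, and
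$$b^N-\langle b^N\rangle\to\widetilde T\ \text{ in }\mathcal H,\qquad\lim_N\limsup_n\|T_n-b^N(F_n)\|_{L^q}=0.$$
The second statement follows from (H3), because $|T_n-\tau_NT_n|\le2|T_n-T^i(F_n)|$ whenever $N\ge\sup|T^i|$.

The sequence $\mathcal R_na_n$ is bounded and weakly null in $L^{q'}$. In (14) we may therefore replace $T_n$ by $b^N(F_n)-\langle b^N\rangle$, with an error that vanishes as $N\to\infty$. Hence, for all $a,d\in\mathcal A$,

$$\limsup_n\Big|(\theta\ell,a)-\int_Qd_n:\mathcal R_na_n\Big|\le C\|\theta\widetilde T-d\|\,\|a\|.\tag{15}$$

Put $L_d=\limsup_n\|\mathcal R_nd_n\|_{L^2}$. Taking the supremum over $\|a\|\le1$ in (15) gives
$$\|\theta\ell\|\le L_d+C\|\theta\widetilde T-d\|.$$
Taking $a=d$ and using (13) gives
$$(\theta\ell,d)\le-cL_d^2+C\|\theta\widetilde T-d\|\,\|d\|.$$
Let $d\to\theta\widetilde T$. Then $(\theta\ell,\theta\widetilde T)\le-c\|\theta\ell\|^2$. Since $\theta$ is arbitrary and $\langle\ell\rangle=0$, this is (12).

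### Step 5. A local defect inequality

Let $\mathcal N\subset Q$ be the set where $\nu_{t,x}$ is not a Dirac mass. Fix $\varepsilon>0$ and a nonzero $b\in C_c^1(\mathcal G)$ with $b\ge0$. Put
$$\mathcal K=\operatorname{supp}b,\qquad E=\{\langle b\rangle>\varepsilon\}.$$
Constants in this step may depend on $b$ and $\varepsilon$.

On $E$ we have $\nu(\mathcal K)\ge\varepsilon/\max b$. Also
$$\nu(\mathcal K)|\langle T\rangle|^2\le2\operatorname{Var}T+2\max_{\mathcal K}|T|^2.$$
Thus (6) and (11) imply

$$\langle\varphi^2\rangle\in L^1(E).\tag{16}$$

Choose $\zeta\in C_c^\infty(\mathcal G;[0,1])$ equal to $1$ on an open set $\mathcal U\supset\mathcal K$. Choose $Y\in C_c^\infty(\mathcal G;\mathbb R^{3\times3})$ with $Y(F)=F$ on $\operatorname{supp}\zeta$. Define
$$\psi=(1-\zeta)\varphi,\qquad Z=\langle\psi\rangle+\operatorname{Var}Y.$$
So $Z$ measures energy far from $\mathcal K$ and variance near it. On $E$, we have $Z=0$ exactly when $\nu$ is a Dirac mass.

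Let $a$ be bounded on $\mathcal G^*$ and Lipschitz on $\operatorname{supp}\zeta$. Since $\psi\ge c$ outside that support,
$$|a(F_1)-a(F_2)|^2\le C_a\big(|Y(F_1)-Y(F_2)|^2+\psi(F_1)+\psi(F_2)\big).$$
Integrating against $\nu\otimes\nu$ gives

$$\operatorname{Var}a\le C_aZ.\tag{17}$$

In particular, take $a\in C_c^\infty(\mathcal U)$ equal to $1$ on $\mathcal K$. Then $\nu(\mathcal K)\nu(\mathcal U^c)\le CZ$. Hence

$$\langle\varphi1_{\mathcal U^c}\rangle\le\langle\psi\rangle+C\nu(\mathcal U^c)\le CZ\qquad\text{on }E.\tag{18}$$

*The variance.* Put $\widetilde Y=Y-\langle Y\rangle$. By (7), Lemma 2 and $\langle\ell\rangle=0$,
$$D\operatorname{Var}Y=2\langle\widetilde Y:XY\rangle+2\langle\widetilde Y:Y'[\ell F]\rangle+\langle|\widetilde Y|^2\operatorname{tr}\ell\rangle.$$
The first term is a covariance. The function $XY$ is a linear combination of compactly supported Lipschitz functions, with coefficients $1$ and the entries of $\nabla v$. Thus (17) gives

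$$D\operatorname{Var}Y\le C(1+|\nabla v|)Z+CZ^{1/2}\langle|\ell|^2\rangle^{1/2}.\tag{19}$$

*The energy tail.* From $\xi\ge0$ and (6),
$$X\psi=(1-\zeta)(\varphi'F^\top:\nabla v-\xi)-\varphi X\zeta\le C(1+|\nabla v|)\varphi1_{\mathcal U^c}.$$
Moreover $T_\psi=T-T_{\zeta\varphi}$, and $T_{\zeta\varphi}\in C_c^1$. By (12) and (17),

$$\langle T_\psi:\ell\rangle\le-c\langle|\ell|^2\rangle+CZ^{1/2}\langle|\ell|^2\rangle^{1/2}.\tag{20}$$

Since $\psi$ need not belong to $\mathcal C$, define
$$\psi_i=\zeta_i\psi+(1-\zeta_i)k\in\mathcal C,\qquad Z_i=\langle\psi_i\rangle+\operatorname{Var}Y\ge0.$$
By (5), $T_{\psi_i}\to T_\psi$ pointwise, $|T_{\psi_i}|\le C\varphi$, and
$$X\psi_i\le C(1+|\nabla v|)\varphi1_{\mathcal U^c}+\frac Ci\varphi\,(|\nabla v|+|\Pi|).$$

Apply (7) to $\psi_i$ and combine (18)–(20) using Young's inequality. The errors are controlled by (16) and dominated convergence. We obtain $Z_i\to Z$ a.e. on $E$, and

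$$DZ_i\le C(1+|\nabla v|)Z+o_i\quad\text{on }E,\qquad o_i\to0\text{ in }L^1(E).\tag{21}$$

The right side is integrable on $E$, again by (16).

### Step 6. The Young measure is a Dirac mass

Choose $\chi_\varepsilon\in C^1(\mathbb R)$ vanishing on $(-\infty,\varepsilon]$, with $0\le\chi_\varepsilon'\le1$ and $\chi_\varepsilon'=1$ on $[2\varepsilon,\infty)$. For $\lambda>0$ let $H_\lambda(s)=s/(s+\lambda)$.

Apply Lemma 2 to $\chi_\varepsilon(\langle b\rangle)H_\lambda(Z_i)$ and integrate over $(0,t)\times\Omega$. For large $i$ its initial value is zero, because $\psi_i=0$ on $\mathcal K$ and the initial variance vanishes.

Use (21), let $i\to\infty$, and then let $\lambda\to0$. The functions $ZH_\lambda'(Z)$ are bounded by $1/4$ and tend pointwise to zero. On $E$, $H_\lambda(Z)\to1_{\mathcal N}$. Thus, for a.e. $t$,

$$\int_\Omega1_{\mathcal N}\chi_\varepsilon(\langle b\rangle)(t)\le\int_0^t\!\!\int_\Omega1_{\mathcal N}\Big(\chi_\varepsilon'(\langle b\rangle)D\langle b\rangle+\chi_\varepsilon(\langle b\rangle)\operatorname{div}v\Big).$$

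The constants depending on $b$ and $\varepsilon$ have now disappeared.

Where $\langle b\rangle=0$, both $b$ and $b'$ vanish $\nu$-a.e., since $b\ge0$. Hence $D\langle b\rangle=0$ there. Letting $\varepsilon\to0$ gives
$$\int_\Omega1_{\mathcal N}\langle b\rangle(t)\le\int_0^t\!\!\int_\Omega1_{\mathcal N}\big\langle T_b:(\nabla v+\ell)-b':F\Pi\big\rangle.$$

Take $b=\sigma\zeta_i$. Since $T_\sigma=0$ and $-\sigma':F\Pi=\sigma\operatorname{tr}\Pi\le0$, (5) bounds the right side by
$$\frac Ci\int_Q\big\langle\sigma(|\nabla v|+|\ell|+|\Pi|)\big\rangle.$$
This tends to zero, so $\langle\sigma\rangle=0$ a.e. on $\mathcal N$. But $\langle\sigma\rangle=0$ forces $\nu=\delta_\infty$, which is a Dirac mass.

Hence $|\mathcal N|=0$. The sequence $F_n$ converges in measure, and a subsequence converges a.e. This proves Theorem 3. $\square$

## 5. Proof of Theorem 1

We use two approximations. A parameter $R$ truncates large expansions and adds a small relaxation under compression, which puts the entire stress in $L^2$. A parameter $n$ smooths the transporting velocity. Theorem 3 is applied first as $n\to\infty$ and then as $R\to\infty$.

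### 5.1. The truncated material

Choose a smooth, concave, nondecreasing function $j_1$ with $j_1(s)=s$ for $s\le1$ and $j_1(s)=2$ for $s\ge3$. For integers $R\ge2$ put
$$j(J)=Rj_1(J/R),\qquad\alpha=j/J,\qquad\hat F=\alpha^{1/3}F,\qquad k=R^\beta,\qquad h_R=h(j).$$
Then $\det\hat F=j$ and $0\le j'\le\alpha\le1$. Define
$$\varphi_R(F)=\alpha\varphi(\hat F)+(1-\alpha)k.$$

A variation $LF$ of $F$ induces the variation $\big(\operatorname{dev}L+\frac{j'}{3\alpha}(\operatorname{tr}L)\mathbb I\big)\hat F$ of $\hat F$. Differentiating $J\varphi_R=j\varphi(\hat F)+k(J-j)$ therefore gives $T_R:=T_{\varphi_R}=S_R-p_R\mathbb I$, where
$$S_R=\alpha S(\hat F),\qquad p_R=j'p(\hat F)-(1-j')k.$$

Set
$$\omega=R^{-1}(p_R)_+,\qquad\Pi_R=\Pi(\hat F)-\tfrac13\omega\mathbb I.$$
The corresponding dissipation is
$$\xi_R=F^\top\varphi_R':\Pi_R=\alpha\xi(\hat F)+R\omega^2+\omega\varphi_R\ge0.$$
At $\infty$ we use the conventions of Section 4, together with $J=\infty$, $j=2R$ and $\omega=\xi_R=0$.

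For $J\le R$ the energy is unchanged. For $J\ge R$, the quantities $h_R$ and $k$ are comparable. Using $j'\le\alpha$, we obtain from (A1)–(A3), uniformly in $R$ and on all of $\mathcal G^*$,

$$
\begin{gathered}
c(h_R+|S_R|)\le\varphi_R\le C(h_R+|S_R|),\qquad|p_R|\le C\varphi_R,\\
p_R\operatorname{sgn}(1-J)\ge ch_R-C(1+|S_R|),\qquad|S_R|^2\le C(1+\xi_R).
\end{gathered}\tag{22}
$$

In particular, $(\varphi_R,\Pi_R)$ satisfies (6).

**Initial data.** There are smooth $\mathcal G$-valued maps $F_0^R$ such that $F_0^R\to F_0$ a.e., $\varphi(F_0^R)\to\varphi(F_0)$ in $L^1$, and $\det F_0^R\le R$.

To construct them, first replace $F_0$ by $\mathbb I$ where $\varphi(F_0)$ is large. Approximate the result by a map that is constant on finitely many disjoint closed cubes and equals $\mathbb I$ elsewhere. Join these constants to $\mathbb I$ along paths in the connected set $\mathcal G$, within sufficiently thin collars of the cubes. Finally, index the sequence slowly enough that $\det F_0^R\le R$.

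Choose smooth $r_0^R\in[r_-,r_+]$ converging a.e. to $\rho_0\det F_0$, and put
$$\rho_0^R=r_0^R/\det F_0^R,\qquad v_0^R=(\rho_0/\rho_0^R)^{1/2}v_0\in L^2.$$
The initial densities and momenta converge in $L^1$, and the initial energies converge to $E_0$.

### 5.2. Smoothing that respects the boundary condition

Let $\mathcal X$ be the Banach space of $C^2$ fields, on a large closed ball containing $\overline\Omega$, that are tangent to $\partial\Omega$.

**Lemma 4.** *There are linear maps $\Lambda_n:V\to\mathcal V$, compact into $\mathcal X$, and mollifiers $\eta_n$ with radii tending to zero, such that:*

1. *$\|\Lambda_n\|_{V\to V}\le4$, $\Lambda_n\to\mathrm{Id}$ strongly on $V$, and $\|\Lambda_n-\mathrm{Id}\|_{V\to L^2}\to0$.*
2. *For each compact $K\subset\Omega$ and large $n$, $\Lambda_nw=\eta_n*w$ on $K$. If $\operatorname{supp}w\subset K$, this holds on all of $\Omega$.*

*Proof.* Let $\pi_i$ be orthogonal projections of $V$ onto increasing finite-dimensional subspaces of $\mathcal V$ with dense union. Fix smooth extensions of their basis fields.

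For fixed $n$, choose smooth $\chi_1,\chi_2$ with $\chi_1^2+\chi_2^2=1$, $\chi_1\in C_c^\infty(\Omega)$, and $\chi_1=1$ at all points of $\Omega$ at distance at least $1/n$ from $\partial\Omega$. With mollifiers $\eta^i$ of radius $1/i$, put
$$E_iw=\chi_1\,\eta^i*(\chi_1w)+\chi_2\,\pi_i(\chi_2w).$$
Then $E_i\to\mathrm{Id}$ strongly on $V$.

If $w_i\rightharpoonup0$ in $V$, Rellich's theorem shows that $w_i$ and $\pi_i(\chi_2w_i)$ tend to zero in $L^2$. Hence $E_iw_i\to0$ in $L^2$, and $\limsup\|E_iw_i\|_V\le2\limsup\|w_i\|_V$.

Splitting a bounded sequence into its weak limit and a weakly null part now gives
$$\limsup_i\|E_i\|_{V\to V}\le3,\qquad\|E_i-\mathrm{Id}\|_{V\to L^2}\to0.$$
Take $\Lambda_n=E_{i(n)}$, with $i(n)\ge n$ so large that $\|E_{i(n)}\|\le4$ and both $\|E_{i(n)}-\mathrm{Id}\|_{V\to L^2}$ and $\|(E_{i(n)}-\mathrm{Id})\pi_n\|_{V\to V}$ are at most $1/n$. $\square$

### 5.3. Approximate solutions

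Fix $n$ and a large $R$. Given $u\in L^2(I;\mathcal X)$, solve

$$\partial_tF+u\cdot\nabla F=(\nabla u)F-F\Pi_R(F),\qquad\partial_tr+u\cdot\nabla r=0\tag{23}$$

by characteristics, with data $F_0^R$ and $r_0^R$. The flow preserves $\Omega$, because $u\cdot\nabla1_\Omega=0$ in distributions.

Along a characteristic,
$$\dot\varphi_R+\xi_R\le C|\nabla u|\varphi_R,\qquad\dot J=J(\operatorname{div}u+\omega).$$
The first inequality bounds $\varphi_R$ and $\int\omega^2\,dt$. The second equation then bounds $J$ above and away from zero. Thus $\varphi(\hat F)$ is bounded, and $F$ remains in a compact subset of $\mathcal G$.

The solution of (23) is therefore global and Lipschitz in $x$, with time derivative in $L^2(I;L^\infty)$. These bounds are uniform for bounded $u$, and the solution depends continuously on $u$ in the uniform norm. The density $\rho=r/J$ is bounded away from zero and satisfies
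$$\partial_t\rho+\operatorname{div}(\rho u)=-\omega\rho,\qquad r_-\sigma\le\rho\le r_+\sigma.$$

Next solve, for all $w\in V$ and with $v(0)=v_0^R$,

$$\int_\Omega\rho(\partial_tv+u\cdot\nabla v)\cdot w+\mathbb De(v):e(w)+T_R(F):\nabla\Lambda_nw=\int_\Omega\rho g\cdot w,\tag{24}$$

where the time derivative is understood in duality. Replacing $w$ by $w/\rho$ gives a standard linear parabolic problem. It satisfies Gårding's inequality by Korn's inequality. It has a unique solution $v\in L^2(I;V)\cap C(\bar I;L^2)$, with $\partial_tv\in L^2(I;V^*)+L^1(I;L^2)$.

The map $u\mapsto\Lambda_nv$ is compact on $L^2(I;\mathcal X)$. This follows from Aubin–Lions and the estimate $\|\Lambda_nw\|_{\mathcal X}\le\varepsilon\|w\|_V+C_\varepsilon\|w\|_{L^2}$. It is continuous by uniqueness in (24).

Suppose $u=\lambda\Lambda_nv$ with $0<\lambda\le1$. Test (24) with $\lambda v$ and use (23). This gives

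$$\frac d{dt}\int_\Omega\Big(\frac\lambda2\rho|v|^2+\varphi_R\Big)+\int_\Omega\Big(\lambda\mathbb De(v):e(v)+\frac\lambda2\omega\rho|v|^2+\xi_R\Big)=\lambda\int_\Omega\rho g\cdot v.\tag{25}$$

The total mass is nonincreasing. Gronwall's lemma therefore bounds the energy and the dissipation in (25) independently of $\lambda$, $n$ and $R$.

In particular $\int_\Omega j^\beta\le C$. For large $R$, this implies $J\le C$, and hence $\rho\ge c$, on at least half of $\Omega$ at every time. By (K), $\lambda\|v\|_{L^2(I;V)}^2\le C$.

Schaefer's theorem now gives a solution $(\rho_n,v_n,F_n)$ of (23)–(24) with $u_n=\Lambda_nv_n$. It satisfies (25) with $\lambda=1$. Uniformly in $n$ and $R$, $v_n$ is bounded in $L^2(I;V)$, $\rho_n$ in $L^\infty(I;L^\gamma)$, and $\rho_nv_n$ in $L^\infty(I;L^{9/7})$.

The artificial sinks are small. Write $\omega_n=\omega(F_n)$. Splitting at $\sigma=A$ and using $\sigma^\gamma\le C\varphi_R$ gives
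$$\int_Q\omega_n\rho_n\le C\big(AR^{-1/2}+A^{1-\gamma}\big).$$
Together with the bound on $\int_Q\omega_n\rho_n|v_n|^2$, this yields

$$\lim_{R\to\infty}\sup_n\int_Q\omega_n\rho_n(1+|v_n|)=0.\tag{26}$$

### 5.4. The limit $n\to\infty$

Constants in this subsection may depend on $R$. By (22), $h_R\le C(1+\omega+|S_R|)$. Hence $h_R(F_n)$ and $T_R(F_n)$ are bounded in $L^2(Q)$, and $\rho_n$ is bounded in $L^{2\gamma}(Q)$.

We also need an estimate without the factor $\alpha$. From (23),
$$\frac d{dt}\int_\Omega\varphi(\hat F_n)+\int_\Omega\xi(\hat F_n)\le C\int_\Omega\varphi(\hat F_n)(|\nabla u_n|+\omega_n).$$
By (A1) and (A3), $\varphi(\hat F)^2\le C(h_R^2+\xi(\hat F))$. Young's inequality therefore bounds $\varphi(\hat F_n)$ and $\Pi_R(F_n)$ in $L^2(Q)$.

Put $\Theta=\alpha(\varphi(\hat F)+k)$. Then
$$|T_R-k\mathbb I|+|\varphi_R-k|+\sigma\le C\Theta.$$
Outside the compact set $\{J\le A,\ \varphi(\hat F)\le A\}$, either $\alpha\le2R/A$ or $\varphi(\hat F)>A$. Consequently

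$$\lim_i\sup_n\|((1-\zeta_i)\Theta)(F_n)\|_{L^{3/2}(Q)}=0.\tag{27}$$

Thus (H2)–(H4) hold for the truncated material.

The functions $\omega_n\rho_n$ and $\omega_n\rho_nv_n$ are bounded in $L^s(Q)$ for some $s>1$. For the second, write it as $\sqrt{\omega_n\rho_n}\cdot\sqrt{\omega_n\rho_n}\,v_n$. Pass to a subsequence, and denote their weak limits by $s_R$ and $f_R$.

Lemma 4, the equations, Arzelà–Ascoli and (W) give
$$v_n,u_n\rightharpoonup v_R\ \text{in }L^2(I;V),\qquad\rho_n\to\rho_R\ \text{in }C_w(\bar I;L^\gamma),\qquad\rho_nv_n\to\rho_Rv_R\ \text{in }C_w(\bar I;L^{9/7}).$$
By Lemma 4(2), (H1) holds with $m_n=\rho_nv_n$ and $f_n=\rho_ng-\omega_n\rho_nv_n$.

Theorem 3 gives a subsequence with $F_n\to F_R$ a.e. in $\mathcal G^*$. By (27), $T_R(F_n)$, $\varphi_R(F_n)$ and $\sigma(F_n)$ converge in $L^{3/2}$ to their values at $F_R$. The convective terms converge by (W). We obtain

$$
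\begin{aligned}
&\partial_t\rho_R+\operatorname{div}(\rho_Rv_R)=-s_R,\qquad r_-\sigma(F_R)\le\rho_R\le r_+\sigma(F_R),\\
&\partial_t(\rho_Rv_R)+\operatorname{div}(\rho_Rv_R\otimes v_R)=\operatorname{div}\big(T_R(F_R)+\mathbb De(v_R)\big)+\rho_Rg-f_R.
\end{aligned}\tag{28}
$$

Equation (3) holds with $\Pi_R$, and $\Pi_R(F_R)\in L^2(Q)$. Inequality (4) holds with $\varphi_R$, $\xi_R$ and the approximate data. This follows from (25), Fatou's lemma, and weak lower semicontinuity, using the convexity of $(\rho,m)\mapsto|m|^2/\rho$.

The uniform bounds of Section 5.3 on the energy, $\xi_R$ and the velocity persist. By (26), $s_R,f_R\to0$ in $L^1(Q)$.

### 5.5. A uniform pressure estimate

Constants are again independent of $R$. We adapt Lions' pressure estimate, using a test function that changes sign at $J=1$. Put
$$B=J^{-1/5}-j^{\beta/9},\qquad w=J^{-1/5}+j^{\beta/9},$$
evaluated at $F_R$. Then
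$$\operatorname{sgn}B=\operatorname{sgn}(1-J),\qquad w-2\le|B|\le w,\qquad|JB'(J)|\le Cw,\qquad w^9\le Ch_R.$$
In particular, $w$ is bounded in $L^\infty(I;L^9)$. Applying (E) to $B-B(\infty)$ gives
$$\partial_tB+\operatorname{div}(Bv_R)=(B+JB')\operatorname{div}v_R+JB'\omega.$$
The right side is bounded in $L^2(I;L^{18/11})$, and $Bv_R$ is bounded in $L^2(I;L^{18/5})$.

Let $\bar B$ be the spatial mean of $B$, and set $\Phi=\mathcal B(B-\bar B)$. By (B) and the embedding $W^{1,18/13}\subset L^{18/7}$,
$$\|\Phi\|_{L^\infty(I;W_0^{1,9})}+\|\Phi\|_{L^\infty(Q)}+\|\partial_t\Phi\|_{L^2(I;L^{18/5})}\le C.$$

Test the momentum equation in (28) with $\vartheta(t)\Phi$, where $\vartheta\in C_c^\infty(I;[0,1])$ and $\|\vartheta'\|_{L^1}\le2$. This is allowed by density, since $T_R(F_R)\in L^2$ for fixed $R$.

The inertial terms are uniformly bounded, because $\rho_Rv_R$ is bounded in $L^\infty(I;L^1)\cap L^2(I;L^{18/13})$ and $\rho_R|v_R|^2$ is bounded in $L^1(I;L^{9/8})$. The viscous and deviatoric stresses are bounded in $L^2(Q)$. The forces and $p_R\bar B$ are bounded in $L^1(Q)$.

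Letting $\vartheta\uparrow1$, we obtain $\int_Qp_RB\le C$. By (22), it follows that $\int_Qwh_R\le C$. Since $h_R^{1/(5\gamma)}\le Cw$ and $\gamma+1/5\ge2$, we conclude that

$$\|\sigma(F_R)\|_{L^2(Q)}+\|T_R(F_R)\|_{L^{q_0}(Q)}\le C,\qquad q_0=1+\frac1{5\gamma}.\tag{29}$$

### 5.6. The limit $R\to\infty$

We have $\varphi_R\ge c\min\{\varphi,R^\beta\}$ on $\mathcal G$, and $\varphi_R(\infty)=R^\beta$. Since $\varphi$ has compact sublevel sets, the energy bound gives

$$\lim_i\limsup_R\big|\{\zeta_i(F_R)\ne1\}\big|=0.\tag{30}$$

Apply Theorem 3 to the original material, with $k=1$, Dirac kernels, and stresses $T_R(F_R)$. Assumption (6) follows from (A1)–(A3). Along a subsequence, the other hypotheses hold as follows.

- (H1) follows from (28), the energy bounds, and $s_R,f_R\to0$ in $L^1$.
- (H2) holds because $\Pi_R\to\Pi$ locally uniformly and $F_0^R\to F_0$ a.e.
- (H3) holds for $1<q<q_0$ by (29) and (30), since $T_R=T$ on $\operatorname{supp}\zeta_i$ for large $R$. The deviatoric stresses are bounded in $L^2$ by (22).
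- (H4) follows from (29) and the bound $|\Pi|^2\le C(1+\xi_R)$, valid on $\operatorname{supp}\zeta_i$ for large $R$.

Thus a subsequence satisfies $F_R\to F$ a.e., and (30) shows that $F\in\mathcal G$ a.e. By (29) and Vitali's theorem, $T_R(F_R)\to T(F)$ and $\sigma(F_R)\to\sigma(F)$ in $L^1(Q)$.

As before, $v_R\rightharpoonup v$ in $L^2(I;V)$, $\rho_R\to\rho$ in $C_w(\bar I;L^\gamma)$, and $\rho_Rv_R\to\rho v$ in $C_w(\bar I;L^{9/7})$. Using (W), we pass to the limit in (28) and (3), including the initial data and the bounds $r_-\sigma\le\rho\le r_+\sigma$.

Finally, $\varphi_R(F_R)\to\varphi(F)$ and $\xi_R(F_R)\to\xi(F)$ a.e. Fatou's lemma and weak lower semicontinuity give (4). The remaining integrability statements follow from (29), (4) and (A3). This proves Theorem 1. $\square$
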